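\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
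\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\diag}{diag}

\title{An Euler system for Asai representations of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a CM extension and $F'/F$ a totally real quadratic \'etale algebra. An automorphic representation of a unitary group in $n$ variables over $F'$ has an Asai $L$-function over $E$, of degree $n^2$. For ordinary representations of trivial weight, with $n\ge 3$ and $F\neq\Q$, we construct an anticyclotomic Euler system for the associated Galois representation twisted by a CM character. Its bottom class is the Abel--Jacobi class of Fourier--Jacobi type. For definite unitary groups the same method gives a $p$-adic measure. When $F'=F\times F$, we show that the square of this measure interpolates central Rankin--Selberg values, over any CM field.
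\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A conjugate self-dual Galois representation of a CM field, of weight $-1$ and root number $-1$, is expected to carry an \emph{anticyclotomic Euler system}. This is a family of cohomology classes over ring class fields whose norms are related by Euler factors. Heegner points are the model, and such families are the main tool for bounding Selmer groups in rank one. Few examples are known in large dimension.

The Gan--Gross--Prasad conjectures suggest where to look. In the Bessel case $\mathrm U(n)\times \mathrm U(n+1)$, Y.~Liu \cite{Liu23} constructed an Iwasawa cohomology class from diagonal cycles, together with a $p$-adic $L$-function for the other root number. Lai and Skinner \cite{LS} constructed the full Euler system. We treat the Fourier--Jacobi case $\mathrm U(n)\times \mathrm U(n)$ and its twisted form \cite{GGP}, in which the Rankin--Selberg product becomes an Asai $L$-function. The relevant cycles were introduced by Y.~Liu \cite{Liu21} and Z.~Zhang \cite{Zha}. For $n=2$ over an imaginary quadratic field, Alonso, Castella and Rivero \cite{ACR1,ACR2} obtain Euler systems for these representations from triple products. That approach is special to rank two, and to our knowledge the problem has been open for every $n\ge3$.

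The new difficulty is that a Fourier--Jacobi cycle depends on a theta class in $H^1$ of a ball quotient. The central character of this class must change with the anticyclotomic twist. So infinitely many theta classes are needed, and their denominators must be bounded uniformly. We obtain the bound from the coherent cohomology of an indefinite line bundle on a CM abelian scheme.

Several of our techniques come from elsewhere. Varying a cohomology class together with the embedding along which it is pushed forward is the method of Lei, Loeffler and Zerbes \cite{LLZ}. Loeffler and Williams \cite{LW} showed that the same norm relations produce $p$-adic measures when applied to Betti cohomology, and Loeffler \cite{Loe} recast them in terms of open orbits. The use of local multiplicity one to prove norm relations is from \cite{LSZ}. Passing from equivariant coherent cohomology to group cohomology, by restricting to a section, is the device used by Kings and Sprang \cite{KS} for Eisenstein classes.

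\subsubsection*{Note}
D.~Liu \cite{DLiu} has constructed $p$-adic $L$-functions for $\GL_n\times\GL_n$ over CM fields which interpolate the $L$-values themselves, rather than their square roots. He reports that Beuzart-Plessis and Dimitrakopoulou have announced a construction for definite $\mathrm U(n)\times\mathrm U(n)$ over $\Q$, using Fourier--Jacobi periods and Mumford's theta series. We therefore claim no priority for the case $F=\Q$ of Theorem~\ref{thmB}, nor for the use of algebraic theta functions on definite groups. For $n=2$ and $F=\Q$ see also \cite{Hsi}.

\subsection{Statement of the main theorems}

Complete definitions are given in \S\ref{sec:prelim}. Fix a prime $p$ and an isomorphism $\C\cong\C_p$, and let $R$ be the ring of integers of $\C_p$. Let $\Phi$ be a $p$-ordinary CM type of $E$, and $\mu$ a conjugate-symplectic character of weight one and type $\Phi$. Let $V$ be a skew-Hermitian space of dimension $n$, and put
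\[ H=\mathrm U(V),\qquad G=\operatorname{Res}_{F'/F}H_{F'} .\]
Let $\pi$ be a tempered automorphic representation of $G$ of trivial weight, with base change $\Pi$. We write $\cT$ for the set of primes of $F$ which split in both $E$ and $F'$ and at which $\pi$ and $\mu$ are unramified. We assume that the primes above $p$ lie in $\cT$ and that $\pi$ is ordinary at them. For $v\in\cT$, let $P_v$ be the Euler polynomial of $L(s+\half,\As\Pi\otimes\mu)$ at a chosen prime $w\mid v$. For $v\mid p$ there is also a modified polynomial $\cE_v$; see \eqref{eq:euler}.

Suppose first that we are in the \emph{indefinite case} of \S\ref{sec:notation}, so that $n\ge3$, $F\ne\Q$, and $H$ has signature $(n-1,1)$ at one real place and is compact at the others. Let $\cV$ be the Galois representation cut out by $\pi$ in the middle cohomology of the Shimura variety of $G$, twisted by the character attached to $\mu$. If $\omega$ is the Weil representation, the Fourier--Jacobi construction gives a linear map
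\[ Z:\pi_f\otimes\omega_f\longrightarrow H^1(E,\cV).\]
Its definition uses two mild conditions (Assumption~\ref{ass}), which hold if $\Pi$ is cuspidal and $\cV$ has no one-dimensional subrepresentation. Let $\mathcal N$ be the set of ideals of $\mathcal O_F$ which are supported on $\cT$ and are square-free away from $p$.

\begin{mainthm}\label{thmA}
In the indefinite case, suppose that Assumption~\ref{ass} holds. Let $x\in\pi_f\otimes\omega_f$ be a vector whose components at $\cT$ are the standard spherical vectors, and let $E[\m]$ be the anticyclotomic extensions of \S\ref{sec:integralvectors}. Then there are a Galois-stable lattice $T\subset\cV$ and classes
\[ c_\m\in H^1(E[\m],T)\qquad(\m\in\mathcal N)\]
such that $\cor_{E[1]/E}(c_1)=p^kZ(x)$ in $H^1(E,\cV)$ for some $k\ge0$, and
\[
\cor_{E[\m v]/E[\m]}(c_{\m v})=
\begin{cases}
P_v(\sigma_v^{-1})\,c_\m & \text{if } v\nmid p\m,\\
\cE_v(\sigma_v^{-1})\,c_\m & \text{if } v\mid p,\ v\nmid\m,\\
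c_\m & \text{if } v\mid p,\ v\mid\m,
\end{cases}
\]
for all $v\in\cT$. Here $\sigma_v$ is the Frobenius element of \S\ref{sec:shimura}. If $Z\neq0$, then $x$ can be chosen so that $Z(x)\neq0$.
\end{mainthm}

In the \emph{definite case}, where $H$ is compact at infinity, we obtain a measure instead. Let $\Gamma\cong\Z_p^{[F:\Q]}$ be the anticyclotomic Galois group. We view a character $\chi$ of $\Gamma$ of finite order as an automorphic character of $\mathrm U(1)$, and put $\chi_E(a)=\chi(a/\bar a)$.

\begin{mainthm}\label{thmB}
In the definite case, suppose that $p$ is odd, that $F'=F\times F$, and that $\Pi=\Pi_1\boxtimes\Pi_2$ is cuspidal. Suppose that the local period \eqref{eq:localperiod} is not identically zero at each finite place not split in $E$. Then there exist $\Omega\in\C^\times$ and $\mathcal L\in R[[\Gamma]]$ such that, for every character $\chi$ of $\Gamma$ of finite order,
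\[
\mathcal L(\chi)^2=\prod_{v\mid p}\Bigg(\prod_{i+j\le n}\gamma(\half,\eta_{v,ij})^{-1}\prod_{i+j>n}\gamma(\half,\eta_{v,ij}^{-1})^{-1}\Bigg)\cdot\frac{L^{(p)}(\half,\Pi_1\times\Pi_2\otimes\mu\chi_E)}{\Omega}.
\]
Here $L^{(p)}$ omits the factors above $p$ and $\infty$, and the characters $\eta_{v,ij}$ are defined in \eqref{eq:eta}.
\end{mainthm}

We do not prove that $Z\ne0$. The arithmetic Gan--Gross--Prasad conjectures predict that, subject to local conditions, this happens exactly when $L'(\half,\As\Pi\otimes\mu)\neq0$. Theorem~\ref{thmA} has the shape required by the Kolyvagin argument at split primes of Jetchev, Nekov\'a\v r and Skinner, as applied in \cite{ACR1,LS}. We do not carry out that application here.

\subsection{Outline of the construction}

A lattice in $V$ gives a CM abelian variety with a non-degenerate line bundle $L$. The cohomology of $L$ lies in a single degree $d$, which is $0$ in the definite case and $1$ in the indefinite case. As the lattice shrinks, this cohomology becomes $\omega_f$. Restriction to the origin turns a vector $\phi\in\omega_f$ into a class $\theta_\phi$ in $H^d$ of the Shimura variety of $H$. All of this makes sense over $R$, and ordinarity of $\Phi$ shows that the integral structure contains the $R$-valued Schwartz functions at $\cT$ (Theorem~\ref{thm:theta}).

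We then push $\theta_\phi$ forward along Hecke translates of the embedding $H\subset G$. At $v\in\cT$, the group $\GL_n$ has an open orbit on triples made of two flags and a vector. Shrinking the support of $\phi$ and moving the embedding at the same time, we obtain vectors supported on small neighbourhoods of one point of this orbit. In \S\ref{sec:local} we show that these vectors are integral and compute their zeta integrals. The norm relations follow in \S\ref{sec:norm}, and Theorem~\ref{thmB} is proved in \S\ref{sec:padicL}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Basic notation}\label{sec:notation}

Let $F$ be a totally real field with adele ring $\A$, and $E$ a CM quadratic extension. Let $F'$ be $F\times F$ or a totally real quadratic field extension of $F$. We write $E^1$ and $\A^1_{E,f}$ for the groups of elements of norm one, and $G_{E'}$ for the absolute Galois group of a field $E'$. The CM type $\Phi$ is assumed $p$-ordinary: each prime $v\mid p$ of $F$ splits as $w\bar w$ in $E$, and the embeddings inducing $\bar w$ are exactly the elements of $\Phi$ above $v$. For every other split prime $v$ we choose $w\mid v$ arbitrarily. We always identify $E_w=F_v$.

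Let $V=E^n$ be the space of row vectors with the form $(x,y)=\sum\delta_ix_i\bar y_i$, where $\bar\delta_i=-\delta_i\ne0$. Put $\langle x,y\rangle=\operatorname{Tr}_{E/\Q}(x,y)$. The type $\Phi$ makes $V_\R=V\otimes_\Q\R$ a complex vector space, and $\langle\,,\rangle$ is the imaginary part of a Hermitian form $\mathcal H$ on it. Let $d$ be the number of negative eigenvalues of $\mathcal H$. We consider two cases:
\begin{itemize}
\item the \emph{definite case}, $d=0$;
\item the \emph{indefinite case}, $d=1$, in which we also assume $n\ge3$ and $F\ne\Q$.
\end{itemize}
In both cases $H$ and $G$ are anisotropic. We put $H_v=H(F_v)$, and similarly for $G$. If $v$ splits in $E$, the action on $V_w=F_v^n$ identifies $H_v$ with $\GL_n(F_v)$.

\subsection{Shimura varieties}\label{sec:shimura}

For neat open compact subgroups $K\subset H(\A_f)$ and $U\subset G(\A_f)$, let $Y_K$ and $X_U$ be the locally symmetric spaces of $H$ and $G$. In the definite case they are finite sets.

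In the indefinite case they are smooth projective Shimura varieties over $E$, of dimensions $n-1$ and $2n-2$. A bar denotes base change to $\bar E$. For $g\in G(\A_f)$ with $K\subset gUg^{-1}$, translation by $g$ gives a finite morphism
\[ i_g:Y_K\longrightarrow X_U .\]
The determinant identifies $\pi_0(\bar Y_K)$ with $E^1\backslash\A^1_{E,f}/\det K$. By the reciprocity law for connected components and Hilbert's Theorem~90, $G_E$ acts on this set through a surjection onto its group of translations. We write $\sigma_a$ for the Galois element which translates by $a$. For $v$ split in $E$ we put $\sigma_v=\sigma_\varpi$, where $\varpi$ is a uniformiser of $F_v$, viewed in $E^1_v\cong F_v^\times$ by means of $w$. This is a Frobenius element at one of the primes above $v$.

\subsection{The Weil representation}\label{sec:weil}

Let $\mu$ be a character of $\A_E^\times/E^\times$ which restricts on $\A^\times$ to the quadratic character of $E/F$, and satisfies
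\[ \mu_\infty(a)=\prod_{\sigma\in\Phi}\sigma(a)/|\sigma(a)| .\]
Let $\psi$ be the character of $\A_\Q/\Q$ with $\psi_\infty(t)=e^{\pm2\pi it}$; the sign is fixed in \S\ref{sec:bundles}. Let $\omega=\omega_\infty\otimes\omega_f$ be the smooth irreducible representation of the adelic Heisenberg group of $(V,\langle\,,\rangle)$ with central character $\psi$. We write $\tau(u)$ for the operator attached to $u\in V\otimes_F\A$.

The character $\mu$ determines an action of $H(\A)$ on $\omega$ with $h\tau(u)h^{-1}=\tau(uh^{-1})$; see \cite{Kud}. We normalise it so that the following standard formulae hold.
\begin{itemize}
\item[(W1)] At a finite split place, $\omega_v$ is the Schwartz space $\cS(V_w)=\cS(F_v^n)$. The group $V_w$ acts by translations, $V_{\bar w}$ acts by multiplication by characters, and
\[ (h\phi)(x)=\mu_w(\det h)\,|\det h|^{1/2}\phi(xh).\]
\item[(W2)] Consider the tensor factor of $\omega_\infty$ belonging to a coordinate line of $V_\R=(\C^\Phi)^n$. The unit circle acts on it with weights $0,-1,-2,\dots$ if $\mathcal H$ is positive on the line, and with weights $1,2,3,\dots$ if it is negative. The Gaussian has the first weight listed.
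\item[(W3)] The theta functional $\vartheta:\omega\to\C$, given by summation over the rational points of a Lagrangian, is invariant under $H(F)$ and under $\tau(V)$.
\end{itemize}
Replacing $\mu$ by $\mu\chi_E$ twists $\omega$ by $\chi\circ\det$.

\subsection{Automorphic and Galois representations}\label{sec:aut}

Let $\pi$ be an irreducible automorphic representation of $G(\A)$, tempered at every place. We assume that it has \emph{trivial weight}, meaning that $\pi_\infty$ is a discrete series representation with the infinitesimal character of the trivial representation. The set $\cT$ is as in the introduction, and contains all $v\mid p$.

For $v\in\cT$, let $\mathcal O$, $\varpi$ and $q$ be the ring of integers, a uniformiser and the residue cardinality of $F_v$. Let $\bar B\subset\GL_n$ be the lower triangular Borel subgroup and $N$ the upper triangular unipotent subgroup. We have $G_v=\GL_n(F_v)^2$ and $\pi_v=I_\nu\otimes I_{\nu'}$, where $I_\nu$ denotes normalised induction from $\bar B$ of a tuple $\nu$ of unramified unitary characters. Put $\alpha_i=\nu_i(\varpi)$ and $\beta_i=\nu'_i(\varpi)$.

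If $v\nmid p$, these numbers lie in $R^\times$, because $\pi_f$ occurs in cohomology with an integral structure. If $v\mid p$, we assume that $\pi_v$ is \emph{ordinary}: the characters can be ordered, and are ordered, so that
\begin{equation}\label{eq:ord}
q^{\frac{n+1}2-i}\alpha_i\in R^\times\quad\text{and}\quad q^{\frac{n+1}2-i}\beta_i\in R^\times\qquad(1\le i\le n).
\end{equation}
The algebraic character $\mu|\cdot|_E^{1/2}$ has infinity type $\prod_{\sigma\in\Phi}\sigma$. By our choice of $w$, it follows that $\mu_w(\varpi)q^{-1/2}\in R^\times$ for all $v\in\cT$. Set $b_{ij}=\alpha_i\beta_j\mu_w(\varpi)q^{-1/2}$, and define
\begin{equation}\label{eq:euler}
P_v(X)=\prod_{i,j}(1-b_{ij}X),\qquad
\cE_v(X)=\prod_{i+j\le n}\Big(1-\frac1{qb_{ij}X}\Big)\prod_{i+j>n}(1-b_{ij}X).
\end{equation}
For $v\mid p$ we have $b_{ij}\in q^{i+j-n-1}R^\times$, so $\cE_v$ has coefficients in $R$.

For the rest of this subsection we are in the indefinite case. Define a Galois representation by
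\[ M_\pi=\Hom_{G(\A_f)}\Big(\pi_f,\ \varinjlim_UH^{2n-2}\big(\bar X_U,\C_p(n-1)\big)\Big)^{\vee}.\]

\begin{assumption}\label{ass}\mbox{}
\begin{itemize}
\item[(i)] No irreducible constituent of $\varinjlim_UH^{2n-1}(\bar X_U,\C_p)$ is isomorphic to $\pi_f^\vee$ at almost all places.
\item[(ii)] $M_\pi$ has no one-dimensional subrepresentation. Equivalently, $H^0(E^{\mathrm{ab}},M_\pi)=0$.
\end{itemize}
\end{assumption}

If $\Pi$ is cuspidal, then (i) follows from the endoscopic classification \cite{KMSW}: every cohomological representation nearly equivalent to $\pi^\vee$ is then tempered at infinity, and so contributes only in the middle degree.

We also need to know how Galois acts on theta classes.

\begin{theorem}[{Y.~Liu, \cite[\S4]{Liu21}}]\label{thm:liu}
Let $n\ge3$. There is a character $\rho_\mu$ of $G_E$, occurring in $H^1$ of the CM abelian variety attached to $\mu$, with the following property. The group $G_E$ acts by $\rho_\mu$ on every irreducible $H(\A_f)$-submodule of $\varinjlim_KH^1(\bar Y_K,\C_p)$ which is a quotient of $\omega_f$, whatever its central character.
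\end{theorem}

We put $\cV=M_\pi\otimes\rho_\mu^{-1}$. It has weight $-1$ and is defined over a finite extension of $\Q_p$.

\begin{remark}
The Langlands--Kottwitz description of the cohomology of $X_U$ predicts that, for cuspidal $\Pi$, the representation $M_\pi$ is a tensor induction from $E\otimes_FF'$, and that $P_v$ is the Euler polynomial of $\cV^\vee(1)$. Our statements and proofs use only the automorphic definition \eqref{eq:euler}.
\end{remark}

\section{Theta classes and Fourier--Jacobi elements}

\subsection{Theta bundles}\label{sec:bundles}

Call an $\mathcal O_E$-lattice $\Lambda\subset V$ \emph{even} if $\langle\Lambda,\Lambda\rangle\subset2\Z$. Then $\tau$ restricts to an action of $\Lambda$ on $\omega_f$. The torus $A_\Lambda=V_\R/\Lambda$ is a CM abelian variety. Let $L_\Lambda$ be the line bundle on it with Appell--Humbert datum $(\mathcal H,1)$, rigidified at the origin. Equivalently, $L_\Lambda$ is the pullback of the Poincar\'e bundle along $(1,\lambda)$, where $\lambda:A_\Lambda\to A_\Lambda^\vee$ is defined by $\mathcal H/2$.

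For one choice of sign in $\psi$, which we now fix, the map
\[ \phi\longmapsto\big(u\mapsto\vartheta(\tau_\infty(u)\phi)\big)\]
identifies $\omega_\infty\otimes\omega_f^\Lambda$ with the smooth sections of $L_\Lambda$ (see \cite{Tata}). The Dolbeault complex of $L_\Lambda$ becomes $C^\bullet\otimes\omega_f^\Lambda$, where
\[ C^j=\omega_\infty\otimes\textstyle\bigwedge^j(V^{0,1})^\vee \]
and $\bar\partial$ is given by the Lie algebra action of $V^{0,1}$. Evaluation at the origin becomes $\vartheta$. Pullback along $u\mapsto u\gamma$, for $\gamma\in H(F)$, becomes the action of $\gamma$.

By Mumford's vanishing and index theorems \cite[\S16]{Mum}, the cohomology of $L_\Lambda$ is concentrated in degree $d$. Its dimension is $[\Lambda^\vee:\Lambda]^{1/2}$, where $\Lambda^\vee$ is the dual lattice, and this is also the dimension of $\omega_f^\Lambda$. Hence $H^j(C^\bullet)$ vanishes for $j\ne d$ and is a line for $j=d$.

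Let $\xi\in C^d$ be the Gaussian if $d=0$. If $d=1$, let it be the Gaussian times $d\bar u$, where $u$ is the negative coordinate. By (W2), $\xi$ is closed and is fixed by the diagonal torus. It is not exact, since for $d=1$ the torus fixes no non-zero vector of $C^0$. A character of $H_\infty$, or of its standard maximal compact subgroup $K_\infty$, is determined by its restriction to the diagonal torus. So $K_\infty$ fixes $\xi$, and $H_\infty$ fixes the class of $\xi$. We obtain identifications
\begin{equation}\label{eq:coh}
H^d(A_\Lambda,L_\Lambda)=\omega_f^\Lambda ,
\end{equation}
compatible with shrinking $\Lambda$ and with the action of $H(F)$.

\subsection{Theta classes}

If $d=1$, then for each $g\in H_\infty$ there is a unique $b(g)\in\omega_\infty$ with $\bar\partial b(g)=g\xi-\xi$. The function $b$ is a smooth $1$-cocycle.

\begin{definition}
For $\phi\in\omega_f^K$ we define $\theta_\phi\in H^d(Y_K(\C),\C)$ as follows. If $d=0$, it is the function $h\mapsto\vartheta(\xi\otimes h\phi)$. If $d=1$, its restriction to the component indexed by $h\in H(\A_f)$ is the homomorphism
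\[ H(F)\cap hKh^{-1}\longrightarrow\C,\qquad\gamma\longmapsto\vartheta\big(b(\gamma)\otimes h\phi\big).\]
\end{definition}

By (W3) this is well defined, and $\phi\mapsto\theta_\phi$ is $H(\A_f)$-equivariant. For $d=1$ we regard $\theta_\phi$ as an \'etale class, on which $G_E$ acts by $\rho_\mu$ (Theorem~\ref{thm:liu}).

\begin{lemma}
The map $\phi\mapsto\theta_\phi$ is not zero.
\end{lemma}

\begin{proof}
If $\vartheta(y\otimes\phi)=0$ for all $\phi$, then $y=0$, because rational points are dense in a real Lagrangian. This settles the case $d=0$.

Let $d=1$. The matrix coefficients of $\omega_\infty$ vanish at infinity, so $\omega_\infty$ has no non-zero finite-dimensional subrepresentation. Hence $C^0$ and $C^1$ have no non-zero $H_\infty$-invariants. The vectors of $\omega_\infty$ fixed by the centre form an irreducible representation, on which the Casimir operator $\Delta$ acts by a scalar $\lambda$. This representation contains each $b(g)$, and also the vector $y$ with $\Delta\xi=\bar\partial y$. Applying $\Delta$ to the definition of $b$ gives $\lambda b(g)=gy-y$. If $\lambda\ne0$, then $\xi-\lambda^{-1}\bar\partial y$ is a non-zero invariant vector. So $\lambda=0$. Then $y$ is invariant, so $y=0$ and $\Delta\xi=0$.

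Thus $g\mapsto\vartheta(b(g)\otimes\phi)$ is a harmonic function on the ball $H_\infty/K_\infty$, and its differential represents $\theta_\phi$ on the identity component. If $\theta_\phi=0$, the function descends to a compact quotient, so it is constant and equal to zero. If this held for all $\phi$, we would have $b=0$ and $\xi$ would be invariant, which is impossible.
\end{proof}

\subsection{Bounding the denominators}

A superscript $\cT$ denotes the finite components outside $\cT$. For $\phi^\cT\in\omega_f^\cT$, put
\[ \cS(\phi^\cT)=\phi^\cT\otimes{\bigotimes_{v\in\cT}}'\,\cS(F_v^n,R)\subset\omega_f ,\]
where the restricted product is taken with respect to the functions $\one_{\mathcal O^n}$.

\begin{theorem}\label{thm:theta}
For each $\phi^\cT$ there is an integer $k$ such that $p^k\theta_\phi\in H^d(Y_K(\C),R)$ for every $\phi\in\cS(\phi^\cT)$ and every neat $K$ fixing $\phi$.
\end{theorem}

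\begin{proof}
A CM abelian variety has potentially good reduction, so $A_\Lambda$ extends to an abelian scheme $\cA_\Lambda$ over $R$. Homomorphisms extend uniquely. The description by the Poincar\'e bundle extends $L_\Lambda$ as a rigidified line bundle, compatibly with pullback.

The Euler characteristic of $L_\Lambda$ is non-zero. By the vanishing theorem, its cohomology on the special fibre lies in one degree, which is $d$ by semicontinuity. So $H^j(\cA_\Lambda,L_\Lambda)$ is zero for $j\ne d$ and free for $j=d$. By \eqref{eq:coh} we obtain lattices
\[ \cM_\Lambda=H^d(\cA_\Lambda,L_\Lambda)\subset\omega_f^\Lambda ,\]
which grow as $\Lambda$ shrinks. Their union $\cM$ is an $R$-submodule spanning $\omega_f$.

\smallskip\emph{Step 1: if $\phi\in\cM$, then $\theta_\phi$ is $R$-valued on the identity component.}
For $d=0$, the number $\vartheta(\xi\otimes\phi)$ is the value of an integral section along the zero section.

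Let $d=1$ and $\gamma\in H(F)\cap K$. Choose an even lattice $\Lambda$, stable under $\gamma$, with $\phi\in\cM_\Lambda$. Then $\phi$ classifies an $L_\Lambda$-torsor $\mathcal Q$ on $\cA_\Lambda$. Since $\gamma$ fixes $\phi$, there is an isomorphism $\mathcal Q\to\gamma^*\mathcal Q$. Along the zero section this is an automorphism of an $R$-torsor, so it is translation by an element of $R$.

Over $\C$ the isomorphism is unique, because $H^0(A_\Lambda,L_\Lambda)=0$. There $\mathcal Q$ is the sheaf of smooth solutions $s$ of $\bar\partial s=\xi\otimes\phi$, and the isomorphism is $s\mapsto s+b(\gamma)\otimes\phi$. Evaluating at the origin gives $\vartheta(b(\gamma)\otimes\phi)\in R$.

\smallskip\emph{Step 2: $\cM$ is stable under $\tau_f(u)$ for all $u\in V\otimes_F\A_f$.}
By density we may take $u\in V$. Choose $\Lambda$ so small that $\langle u,\Lambda\rangle\subset2\Z$. By (W3), the operator $\tau_f(u)$ is induced by an automorphism of $L_\Lambda$ covering translation by the torsion point $\pm u$. This automorphism has finite order. The torsion point extends to an $R$-point of $\ker(2\lambda)$, so the translation lifts to an automorphism of $L_\Lambda$ over $R$. The two lifts differ by a scalar. Some power of the second lift is multiplication by a unit, so the scalar is a unit.

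\smallskip\emph{Step 3: for $v\in\cT$, the module $\cM$ is stable under multiplication by the characteristic function of any ball in $V_w$.}
Let $\phi\in\cM_\Lambda$, and let $\mathfrak L\supset\Lambda_{\bar w}$ be any lattice in $V_{\bar w}$. Define $\Lambda''$ by replacing $\Lambda_{\bar w}$ with $\mathfrak L$, and shrinking $\Lambda_w$ until the result is even. Put $\Lambda'=\Lambda\cap\Lambda''$.

The kernel $\mathcal K$ of $\cA_{\Lambda'}\to\cA_{\Lambda''}$ is killed by a power of $\bar w$. If $v\nmid p$, it is \'etale of order prime to $p$. If $v\mid p$, then $\cA_{\Lambda'}[\bar w^\infty]$ has dimension equal to its height, because every embedding inducing $\bar w$ lies in $\Phi$. So it is of multiplicative type. In both cases $\mathcal K$ is diagonalisable over $R$.

As $L_{\Lambda'}$ is the pullback of $L_{\Lambda''}$, the module $\cM_{\Lambda'}$ is a representation of the group scheme $\mathcal K$. It is therefore the direct sum of its weight spaces. Over $\C$ these are the eigenspaces of $\tau_f(\mathfrak L)$. By (W1), the projections onto them are multiplication by the characteristic functions of the cosets of the lattice dual to $\mathfrak L$. Letting $\mathfrak L$ grow proves the claim.

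\smallskip\emph{Conclusion.}
Choose $k$ with $p^k\phi^\cT\otimes\bigotimes\one_{\mathcal O^n}\in\cM$. Steps 2 and 3 give $p^k\cS(\phi^\cT)\subset\cM$.

Let $K^\circ=K^\cT\times\prod_{v\in\cT}\GL_n(\mathcal O)$, where $K^\cT$ is an open compact subgroup fixing $\phi^\cT$. Then $K^\circ$ preserves $\cS(\phi^\cT)$, and $H(\A_f)$ is a finite union of double cosets $H(F)h_iK^\circ$. By (W1), $h_i\cS(\phi^\cT)$ is a scalar multiple of $\cS(h_i^\cT\phi^\cT)$. After increasing $k$, we therefore have $p^kh\phi\in\cM$ for all $h\in\bigcup_ih_iK^\circ$ and all $\phi\in\cS(\phi^\cT)$. These elements $h$ represent every component of every $Y_K$, so Step 1 finishes the proof.
\end{proof}

\subsection{The Fourier--Jacobi functional}

Let $\chi$ be a character of $E^1\backslash\A^1_{E,f}$ of finite order. We also write $\chi$ for the locally constant function $\chi\circ\det$ on $Y_K$, for $K$ small enough. Fix a Haar measure on $H(\A_f)$ which gives $\GL_n(\mathcal O)$ volume one at each $v\in\cT$.

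In the definite case we put, for $f\in\pi_f$, $\phi\in\omega_f$ and small $K$,
\begin{equation}\label{eq:Zdef}
Z_\chi(f\otimes\phi)=\vol(K)\sum_{h\in Y_K}f(h)\,\theta_\phi(h)\,\chi(\det h).
\end{equation}

In the indefinite case we need an Abel--Jacobi map. For $f\in\pi_f^U$, define
\[ \pr_f:H^{2n-2}(\bar X_U,\C_p(n-1))\to M_\pi,\qquad\pr_f(y)(j)=\int_{X_U}y\cup j(f).\]
This map is Galois-equivariant, and is compatible with pushforward as $U$ varies.

Let $S$ run over the finite unions of images of maps $i_g$ in $X_U$, and put
\[ \mathcal Z_U=\varinjlim_SH^{2n-1}_S(\bar X_U,\Z_p(n-1)).\]
Each $i_g$ has a Gysin map $i_{g*}:H^1(\bar Y_K,\Z_p)\to\mathcal Z_U$. With coefficients in $\Z_p(n-1)$ there is an exact sequence, equivariant for Galois and for Hecke correspondences,
\begin{equation}\label{eq:les}
\varinjlim_SH^{2n-2}_S(\bar X_U)\to H^{2n-2}(\bar X_U)\to\varinjlim_SH^{2n-2}(\bar X_U-S)\to\mathcal Z_U\to H^{2n-1}(\bar X_U).
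\end{equation}
The first term is spanned by the geometric components of the subschemes $S$, and these are defined over $E^{\mathrm{ab}}$. By Assumption~\ref{ass}(ii), $\pr_f$ kills its image. By Assumption~\ref{ass}(i), there is a spherical Hecke operator $\mathsf t$ which kills $H^{2n-1}(\bar X_U,\C_p)$ and acts as $1$ on $(\pi_f^\vee)^U$. It can be chosen away from any given finite set of places, and it satisfies $\pr_f\circ\,\mathsf t=\pr_f$.

\begin{definition}
Let $E'/E$ be a finite abelian extension, and let $y\in\mathcal Z_U\otimes\C_p$ be a vector on which $G_{E'}$ acts by $\rho_\mu$. Lift $\mathsf ty$ to an element $e$ of the middle term of \eqref{eq:les}, tensored with $\C_p$. We define $\AJ_f(y)\in H^1(E',\cV)$ to be the class of the cocycle
\[ \sigma\longmapsto\pr_f\big(\rho_\mu(\sigma)^{-1}\sigma e-e\big).\]
\end{definition}

Changing $e$ changes the cocycle by a coboundary. Two choices $\mathsf t,\mathsf t'$ both give the same class as $\mathsf t\mathsf t'$. Hence $\AJ_f$ is canonical. It is linear in $f$, and is compatible with pushforward, with translation by $G(\A_f)$, and with the action of $\Gal(E'/E)$ twisted by $\rho_\mu^{-1}$. For small $K$ we put
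\begin{equation}\label{eq:Zindef}
Z_\chi(f\otimes\phi)=\vol(K)\,\AJ_f\big(i_{1*}(\chi\cdot\theta_\phi)\big)\ \in\ \varinjlim_{E'}H^1(E',\cV).
\end{equation}
For trivial $\chi$ the values lie in $H^1(E,\cV)$, and this is the map $Z$ of the introduction.

In both cases $Z_\chi$ is independent of $K$, because $Y_{K'}\to Y_K$ has degree $[K:K']$. It satisfies
\begin{equation}\label{eq:equiv}
Z_\chi(hx)=\chi(\det h)^{-1}Z_\chi(x)\qquad(h\in H(\A_f)).
\end{equation}

\begin{remark}
The classes $\theta_\phi$ are pulled back along maps from $Y_K$ to the CM abelian variety $A_\mu$ attached to $\mu$. The Fourier--Jacobi cycles of \cite{Liu21,Zha} are formed from the resulting maps $Y_K\to X_U\times A_\mu$. Formula \eqref{eq:Zindef} is the Abel--Jacobi invariant of the same geometric data, written without mentioning $A_\mu$.
\end{remark}

\subsection{Integral vectors}\label{sec:integralvectors}

Fix $f^\cT\in\pi_f^\cT$ and $\phi^\cT\in\omega_f^\cT$. Choose a neat $U^\cT$ fixing $f^\cT$, and an open compact $K^\cT\subset U^\cT\cap H(\A_f^\cT)$ fixing $\phi^\cT$. For $v\in\cT$, let $U_v=\GL_n(\mathcal O)^2$, and let $f_v^{\mathrm{sph}}\in\pi_v$ be the spherical vector normalised as in \S\ref{sec:zeta}. Put $U=U^\cT\times\prod U_v$ and $f=f^\cT\otimes\bigotimes f_v^{\mathrm{sph}}$.

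Let $D_{v,0}=\mathcal O^\times$ and $D_{v,r}=1+\varpi^r\mathcal O$ for $r\ge1$. For $\m=\prod v^{r_v}\in\mathcal N$, put
\[ \cG_\m=E^1\backslash\A^1_{E,f}\Big/\Big(\det K^\cT\times\prod_{v\in\cT}D_{v,r_v}\Big).\]
In the indefinite case, let $E[\m]$ be the abelian extension of $E$ with group $\cG_\m$ given by \S\ref{sec:shimura}.

\begin{definition}\label{def:integral}
A vector of $\pi_v\otimes\omega_v$ is \emph{integral of level $r$} if it is a finite sum of vectors
\[ \vol(K_v)^{-1}\sum_{g\in G_v/U_v}a(g)\,gf_v^{\mathrm{sph}}\otimes\phi_v .\]
Here $a:G_v/U_v\to R$ has finite support, $\phi_v\in\cS(F_v^n,R)$, and $K_v\subset H_v$ is an open compact subgroup which fixes both $a$ and $\phi_v$ and satisfies $\det K_v\subset D_{v,r}$.
\end{definition}

\begin{proposition}\label{prop:classes}
There are an integer $k$ and, in the indefinite case, a Galois-stable lattice $T\subset\cV$, with the following property. Let $\m=\prod v^{r_v}\in\mathcal N$ and $x=f^\cT\otimes\phi^\cT\otimes\bigotimes_{v\in\cT} x_v$, where each $x_v$ is integral of level $r_v$ and almost all equal $f_v^{\mathrm{sph}}\otimes\one_{\mathcal O^n}$.
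\begin{itemize}
\item[(i)] In the indefinite case, there is $c\in H^1(E[\m],T)$ with $\sum_{a\in\cG_\m}\chi(a)\sigma_ac=p^kZ_\chi(x)$ for every character $\chi$ of $\cG_\m$.
\item[(ii)] In the definite case, there is $c\in R[\cG_\m]$ with $\chi(c)=p^kZ_\chi(x)$ for every character $\chi$ of $\cG_\m$.
\end{itemize}
\end{proposition}

\begin{proof}
We may ignore the constant $\vol(K^\cT)$. Splitting the functions $a$ into orbits, we may suppose that
\[ x=\vol(K)^{-1}\sum_{h\in K/K_g}hgf\otimes\phi,\qquad K_g=K\cap gUg^{-1},\]
where $K=K^\cT\times\prod K_v$ fixes $\phi\in\cS(\phi^\cT)$. Since $\chi$ is trivial on $\det K$, equation \eqref{eq:equiv} gives $Z_\chi(x)=\vol(K_g)^{-1}Z_\chi(gf\otimes\phi)$.

In the definite case, take $c=p^k\sum_{h\in Y_{K_g}}f(hg)\theta_\phi(h)[\det h]$. The function $f$ takes finitely many values, so Theorem~\ref{thm:theta} gives a uniform $k$.

In the indefinite case, $Z_\chi(x)=\AJ_f(i_{g*}(\chi\cdot\theta_\phi))$, where $i_g$ has source $Y_{K_g}$. Let $\epsilon$ be the characteristic function of the components of $\bar Y_{K_g}$ lying over $1\in\cG_\m$. Then $\sum_a\chi(a)\sigma_a\epsilon=\chi$. So $p^k\AJ_f(i_{g*}(\epsilon\cdot\theta_\phi))$ satisfies the required formula, and it remains to bound its denominator.

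Choose a lattice $T$, defined over a finite extension of $\Z_p$, containing $\pr_fH^{2n-2}(\bar X_U,R(n-1))$. The level $U$ is fixed. So we may use one operator $\mathsf t$ throughout, and a fixed multiple $p^{k_1}\mathsf t$ has coefficients in $R$ and kills $H^{2n-1}(\bar X_U,R)$. Theorem~\ref{thm:theta} gives a fixed $k_2$ with $p^{k_2}i_{g*}(\epsilon\cdot\theta_\phi)\in\mathcal Z_U\otimes R$. For $k=k_1+k_2$, the lift $e$ can be chosen integral in \eqref{eq:les}, and the cocycle takes values in $T$.
\end{proof}

\section{Local test vectors}\label{sec:local}

In this section $v\in\cT$ is fixed, and $\chi$ is a character of $F_v^\times$ of finite order. Whittaker models and $\gamma$-factors are taken with respect to an additive character of conductor $\mathcal O$.

\subsection{Zeta integrals}\label{sec:zeta}

For $f\in I_\nu$, let $W_f$ be the Whittaker function given by the Jacquet integral over $N$, where $N(\mathcal O)$ has volume one. For $f'\in I_{\nu'}$, define $W'_{f'}$ in the same way with the inverse character. With $e_n=(0,\dots,0,1)$, put
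\begin{equation}\label{eq:zeta}
Z_{v,\chi}(f\otimes f'\otimes\phi)=\int_{N\backslash\GL_n(F_v)}W_f(g)\,W'_{f'}(g)\,\phi(e_ng)\,\mu_w\chi(\det g)\,|\det g|^{1/2}\,dg .
\end{equation}
The integral converges because $\pi_v$ is tempered. It is a non-zero functional with the equivariance \eqref{eq:equiv}.

Let $f^\circ$ and $f'^\circ$ be the spherical vectors whose Whittaker functions take the value $1$ at the identity. Put $f_v^{\mathrm{sph}}=f^\circ\otimes f'^\circ$. The \emph{standard spherical vector} $x_{v,0}=f_v^{\mathrm{sph}}\otimes\one_{\mathcal O^n}$ is integral of level $0$. For unramified $\chi$, the usual unramified computation gives
\begin{equation}\label{eq:unram}
Z_{v,\chi}(x_{v,0})=P_v(\chi(\varpi))^{-1}.
\end{equation}

We use two known results. The first is Sun's multiplicity one theorem \cite{Sun}: a functional on $\pi_v\otimes\omega_v$ satisfying \eqref{eq:equiv} is unique up to a scalar. Hence, for $x_v,x_v'\in\pi_v\otimes\omega_v$ and any vector $x^v$ at the other places,
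\begin{equation}\label{eq:multone}
Z_{v,\chi}(x_v)\,Z_\chi(x_v'\otimes x^v)=Z_{v,\chi}(x_v')\,Z_\chi(x_v\otimes x^v).
\end{equation}
For the second, put
\begin{equation}\label{eq:eta}
\eta_{v,ij}=\nu_i\,\nu'_j\,\mu_w\,\chi .
\end{equation}

\begin{theorem}[{Li--Liu--Su--Sun, \cite[Lemma 1.1, Theorem 1.6]{LLSS}}]\label{thm:llss}
There are matrices $z,z'\in\GL_n(\Z)$ with the following properties. Over every local field, the triple $(\bar Bz,\bar Bz',e_n)$ lies in the open $\GL_n$-orbit on $(\bar B\backslash\GL_n)^2\times\mathbb A^n$. Moreover,
\[
\int_{\GL_n(F_v)}f(zg)f'(z'g)\phi(e_ng)\,\mu_w\chi(\det g)|\det g|^{1/2}dg
=\pm\prod_{i+j\le n}\gamma(\half,\eta_{v,ij})\cdot Z_{v,\chi}(f\otimes f'\otimes\phi),
\]
where the sign is a fixed power of $\chi(-1)$.
\end{theorem}

Our characters are unitary, so $s=\half$ lies in the range of convergence of \emph{op.~cit.}, and the $\gamma$-factors are finite and non-zero. The same open orbit is used at $p$ in \cite{DLiu}.

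\subsection{Stabilised vectors}

Let $t=\diag(\varpi^{n-1},\dots,\varpi,1)$ and $N_r=t^rN(\mathcal O)t^{-r}$. Let $f_r\in I_\nu$ be the function supported on $\bar BN_r$ which equals $1$ on $N_r$, and define $f'_r\in I_{\nu'}$ similarly. If $\delta$ is the modulus character of the upper triangular Borel subgroup, then
\begin{equation}\label{eq:fr}
f_r=(\nu\delta^{-1/2})(t)^{-r}\cdot t^rf_0 .
\end{equation}
The number $(\nu\delta^{-1/2})(t)=\prod_i\big(q^{\frac{n+1}2-i}\alpha_i\big)^{n-i}$ lies in $R^\times$. For $v\mid p$ this is \eqref{eq:ord}.

Let $\mathrm{Iw}$ be the upper triangular Iwahori subgroup. For dominant $\lambda\in\Z^n$, put $\mathsf u^\lambda=\delta^{1/2}(\varpi^\lambda)[\mathrm{Iw}\,\varpi^\lambda\,\mathrm{Iw}]$. These are monomials in Bernstein's commuting elements $\mathsf u_1,\dots,\mathsf u_n$, which are invertible in the Iwahori--Hecke algebra over $\Z[q^{\pm1/2}]$.

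\begin{lemma}\label{lem:stab}
We have $f_0=\prod_{i<j}(1-\alpha_j\mathsf u_i^{-1})\,f^\circ$.
\end{lemma}

\begin{proof}
It suffices to compare Whittaker functions. These are continuous in $\alpha$, so we may assume that the $\alpha_i$ are distinct. Then $I_\nu^{\mathrm{Iw}}$ is a direct sum of lines indexed by permutations $s$, and $\mathsf u_i$ acts on the $s$-th line by $\alpha_{s(i)}$. Summing over $N(\mathcal O)/\varpi^\lambda N(\mathcal O)\varpi^{-\lambda}$ shows that $f_0$ spans the line for $s=1$. Clearly $W_{f_0}(1)=1$.

Write $f^\circ=\sum_sf^{(s)}$ accordingly. For dominant $\lambda$, Shintani's formula shows that $W_{\mathsf u^\lambda f^\circ}(1)$ is the Schur polynomial of $\lambda$ evaluated at $\alpha$. Comparing the coefficients of $\alpha^\lambda$ in Weyl's character formula gives
\[ W_{f^{(1)}}(1)=\prod_{i<j}(1-\alpha_j/\alpha_i)^{-1}.\]
If $s\ne1$, then $s(i)>i$ for some $i$, so the operator in the lemma kills $f^{(s)}$. It multiplies $f^{(1)}$ by $\prod_{i<j}(1-\alpha_j/\alpha_i)$. The result is therefore $f_0$.
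\end{proof}

\subsection{Vectors supported on the open orbit}

For $r\ge1$, let
\[ J_r=\GL_n(\mathcal O)\cap t^r\GL_n(\mathcal O)t^{-r}=\bar B(\mathcal O)N_r .\]
The function $f_r$ is right $J_r$-invariant and equals $1$ on $J_r$. Note also that $J_r\subset t^r\,\mathrm{Iw}\,t^{-r}$.

\begin{definition}
For $r\ge1$, put
\begin{align*}
K_r&=\{h\in\GL_n(\mathcal O):\ zhz^{-1}\in J_r,\ z'hz'^{-1}\in J_r,\ e_nh\equiv e_n\bmod\varpi^r\},\\
x_{v,r}&=\vol(K_r)^{-1}\cdot z^{-1}f_r\otimes z'^{-1}f'_r\otimes\one_{e_n+\varpi^r\mathcal O^n}.
\end{align*}
\end{definition}

\begin{lemma}\label{lem:orbit}
Let $g\in\GL_n(F_v)$ satisfy $zgz^{-1}\in\bar BJ_r$, $z'gz'^{-1}\in\bar BJ_r$ and $e_ng\in e_n+\varpi^r\mathcal O^n$. Then $g\in K_r$ and $g\equiv1\bmod\varpi^r$.
\end{lemma}

\begin{proof}
Consider the triples in $(\bar B\backslash\GL_n)^2\times\mathbb A^n$ for which the flags are opposite, and the vector has invertible coordinates in a basis adapted to both flags. They form an open subscheme $\mathcal U$ over $\Z$, which is a $\GL_n$-torsor. Over any field it is the open orbit. Applying Theorem~\ref{thm:llss} over $\mathbf F_q((T))$, we see that $y_0=(\bar Bz,\bar Bz',e_n)$ lies in $\mathcal U(\mathcal O)$. So $g\mapsto y_0g$ is an isomorphism $\GL_n\to\mathcal U$ over $\mathcal O$.

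The hypotheses imply that $y_0g$ is an $\mathcal O$-point congruent to $y_0$ modulo $\varpi^r$. Hence $y_0g\in\mathcal U(\mathcal O)$, so $g\in\GL_n(\mathcal O)$ and $g\equiv1\bmod\varpi^r$. Finally, $\bar BJ_r\cap\GL_n(\mathcal O)=J_r$, so $g\in K_r$.
\end{proof}

\begin{proposition}\label{prop:zeta}
If $r\ge1$ and $\chi$ is trivial on $D_{v,r}$, then
\[ Z_{v,\chi}(x_{v,r})=\pm\prod_{i+j\le n}\gamma(\half,\eta_{v,ij})^{-1},\]
with the sign of Theorem~\ref{thm:llss}. In particular this value is independent of $r$. If $\chi$ is unramified, it equals $\cE_v(\chi(\varpi))/P_v(\chi(\varpi))$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:orbit}, the integrand in Theorem~\ref{thm:llss} is $\vol(K_r)^{-1}\one_{K_r}$, so the integral equals $1$. If $\chi$ is unramified and $X=\chi(\varpi)$, then
\[ \gamma(\half,\eta_{v,ij})^{-1}=\frac{1-(qb_{ij}X)^{-1}}{1-b_{ij}X}.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:integral}\mbox{}
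\begin{itemize}
\item[(i)] If $v\mid p$, there is an integer $k$ such that $p^kx_{v,r}$ is integral of level $r$ for all $r\ge0$.
\item[(ii)] If $v\nmid p$, there is a vector $y_v$, integral of level $1$, with $Z_{v,\chi}(y_v)=1$ for all unramified $\chi$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:stab}, $f_0=\sum_ga(g)gf^\circ$ for a finitely supported, left $\mathrm{Iw}$-invariant function $a$ on $\GL_n(F_v)/\GL_n(\mathcal O)$ with values in $\Z[q^{\pm1/2},\alpha_1,\dots,\alpha_n]$. By \eqref{eq:fr}, the vector $z^{-1}f_r$ is a unit times $\sum_ga(t^{-r}zg)gf^\circ$. The function $g\mapsto a(t^{-r}zg)$ is left $K_r$-invariant, because $t^{-r}zK_rz^{-1}t^r\subset\mathrm{Iw}$. The same applies to $z'^{-1}f'_r$. The group $K_r$ fixes $\one_{e_n+\varpi^r\mathcal O^n}$, and $\det K_r\subset D_{v,r}$ by Lemma~\ref{lem:orbit}. Since $a$ does not depend on $r$, this proves (i). If $v\nmid p$, then $a$ takes values in $R$, so $x_{v,1}$ is integral of level $1$.

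For (ii) we correct the Euler factor modulo $q-1$, as in \cite[\S9.6]{Rub}. Let $A(X)=\prod_{i+j\le n}(-qb_{ij}X)$. Then
\[ A(X)\cE_v(X)=\prod_{i+j\le n}(1-qb_{ij}X)\prod_{i+j>n}(1-b_{ij}X),\]
so $P_v=A\cE_v+(q-1)Q$ for some $Q\in R[X]$. The vector $(q-1)x_{v,0}$ is integral of level $1$, since the matrices in $\GL_n(\mathcal O)$ with determinant in $D_{v,1}$ form a subgroup of index $q-1$.

Let $h=\diag(\varpi^{-1},1,\dots,1)\in H_v$. It multiplies $Z_{v,\chi}$ by $\chi(\varpi)$. It preserves the integral vectors of level $1$, because $\mu_w(\varpi)q^{-1/2}$ is a unit. So
\[ y_v=A(h)\,x_{v,1}+(q-1)Q(h)\,x_{v,0}\]
is integral of level $1$. By \eqref{eq:unram} and Proposition~\ref{prop:zeta}, $Z_{v,\chi}(y_v)=1$.
\end{proof}

\section{Proving the norm relations (Theorem \ref{thmA})}\label{sec:norm}

Write $x=x^\cT\otimes\bigotimes_{v\in\cT}x_{v,0}$. The vector $x^\cT$ is a finite sum of tensors $f^\cT\otimes\phi^\cT$, and we choose $U^\cT$, $K^\cT$ and $T$ to serve for all of them. For $\m=\prod v^{r_v}\in\mathcal N$, define
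\begin{equation}\label{eq:xm}
x_\m=x^\cT\otimes\bigotimes_{v\mid p}x_{v,r_v}\otimes\bigotimes_{v\mid\m,\ v\nmid p}y_v\otimes\bigotimes_{v\in\cT,\ v\nmid p\m}x_{v,0}.
\end{equation}
Propositions~\ref{prop:classes} and~\ref{prop:integral} give an integer $k$, independent of $\m$, and classes $c'_\m\in H^1(E[\m],T)$ such that
\begin{equation}\label{eq:components}
\sum_{a\in\cG_\m}\chi(a)\,\sigma_ac'_\m=p^kZ_\chi(x_\m)
\end{equation}
for all characters $\chi$ of $\cG_\m$. We call the left side the \emph{$\chi$-component} of $c'_\m$. A class in $H^1(E[\m],\cV)$ is determined by its components, and $\sigma_v^{-1}$ multiplies the $\chi$-component by $\chi_v(\varpi)$.

Let $\m v\in\mathcal N$, and let $\chi$ be a character of $\cG_\m$. The $\chi$-component of $\cor(c'_{\m v})$ is the $\chi$-component of $c'_{\m v}$, namely $p^kZ_\chi(x_{\m v})$. The vectors $x_{\m v}$ and $x_\m$ differ only at $v$. So \eqref{eq:multone} gives $Z_\chi(x_{\m v})=\kappa\, Z_\chi(x_\m)$, where $\kappa$ is the ratio of the two local zeta integrals. There are three cases.
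\begin{itemize}
\item If $v\nmid p\m$, then $\chi_v$ is unramified and $\kappa=Z_{v,\chi}(y_v)/Z_{v,\chi}(x_{v,0})=P_v(\chi_v(\varpi))$.
\item If $v\mid p$ and $v\nmid\m$, then $\chi_v$ is unramified and $\kappa=Z_{v,\chi}(x_{v,1})/Z_{v,\chi}(x_{v,0})=\cE_v(\chi_v(\varpi))$.
\item If $v\mid p$ and $r_v\ge1$, then $\kappa=Z_{v,\chi}(x_{v,r_v+1})/Z_{v,\chi}(x_{v,r_v})=1$.
\end{itemize}
Thus the $c'_\m$ satisfy the relations of Theorem~\ref{thmA} modulo torsion.

The torsion submodule of $H^1(E[\m],T)$ is a quotient of $H^0(E[\m],\cV/T)$, which is contained in $H^0(E^{\mathrm{ab}},\cV/T)$. By Assumption~\ref{ass}(ii), the last group is killed by some $p^{k'}$. The classes $c_\m=p^{k'}c'_\m$ therefore satisfy the relations exactly. Taking $\m=1$ and $\chi=1$ in \eqref{eq:components} gives $\cor_{E[1]/E}(c_1)=p^{k+k'}Z(x)$.

Finally, suppose that $Z$ is non-zero on some pure tensor. By \eqref{eq:multone} and \eqref{eq:unram}, it remains non-zero when a component at $v\in\cT$ is replaced by $x_{v,0}$. Finitely many such replacements give a vector $x$ as in the theorem with $Z(x)\ne0$. \qed

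\section{The $p$-adic $L$-function}\label{sec:padicL}

We are now in the definite case, and $p$ is odd.

\subsection{Constructing the measure}

Let $\m_r=\prod_{v\mid p}v^r$, and define $x_{\m_r}$ by \eqref{eq:xm}. The group $\Gamma$ is the maximal torsion-free quotient of $\varprojlim_r\cG_{\m_r}$.

\begin{proposition}\label{prop:measure}
For every $x^\cT$ there are an integer $k$ and $\mathcal L_0\in R[[\Gamma]]$ such that $\mathcal L_0(\chi)=p^kZ_\chi(x_{\m_r})$ whenever $r\ge1$ and $\chi$ factors through $\cG_{\m_r}$.
\end{proposition}

\begin{proof}
Propositions~\ref{prop:classes}(ii) and~\ref{prop:integral}(i) give elements of $R[\cG_{\m_r}]$ with these values. They form an inverse system, by \eqref{eq:multone} and Proposition~\ref{prop:zeta}.
\end{proof}

\begin{remark}
If $F'$ is a field, $\mathcal L_0$ interpolates twisted Fourier--Jacobi periods. Their relation to central Asai values is the subject of \cite{GGP,LWZ}, and we do not claim an interpolation formula in that case.
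\end{remark}

From now on we assume the hypotheses of Theorem~\ref{thmB}, and $\chi$ runs over the characters of $\Gamma$ of finite order. Such a character is trivial at the non-split places, is unramified outside $p$, and satisfies $\chi_v(-1)=1$. By a \emph{constant} we mean a non-zero number independent of $\chi$.

\subsection{The period formula}

For $x,y\in\pi_v\otimes\omega_v$, the \emph{local period} is the absolutely convergent integral
\begin{equation}\label{eq:localperiod}
\cI_{v,\chi}(x,y)=\int_{H_v}(hx\,|\,y)\,\chi_v(\det h)\,dh,
\end{equation}
where $(\,\cdot\,|\,\cdot\,)$ is an invariant inner product. Up to a constant, \eqref{eq:Zdef} is the Fourier--Jacobi period for the character $\mu\chi_E$, with archimedean vector $\xi$. We use the Ichino--Ikeda type formula of Boisseau, Lu and Xue in its polarised form.

\begin{theorem}[\cite{BLX}]\label{thm:blx}
Let $x,y\in\pi_f\otimes\omega_f$ be factorisable. Let $\Sigma$ be a finite set of finite places outside which all data are unramified. Then
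\[ Z_\chi(x)\,\overline{Z_\chi(y)}=C\cdot L^\Sigma(\half,\Pi_1\times\Pi_2\otimes\mu\chi_E)\prod_{v\in\Sigma}\cI_{v,\chi}(x_v,y_v)\]
for a constant $C$.
\end{theorem}

The constant $C$ contains the adjoint $L$-value of $\pi$. It also contains the archimedean periods, which are positive because $H_\infty$ is compact and fixes $\xi$.

At any finite split place, formula \eqref{eq:zeta} defines a non-zero functional $Z_{v,\chi}$ on the Whittaker models, even if the data are ramified. The next lemma is a version of a familiar identity; we need its uniformity in $\chi$.

\begin{lemma}\label{lem:split}
At a finite split place, $\cI_{v,\chi}(x,y)=C_v\,Z_{v,\chi}(x)\overline{Z_{v,\chi}(y)}$ for a constant $C_v$.
\end{lemma}

\begin{proof}
By multiplicity one, the identity holds with a factor $C_v(\chi)$. Fix $m\ge1$ with $\mu_w$ trivial on $1+\varpi^m\mathcal O$. It suffices to find $x$ for which $\cI_{v,\chi}(x,x)$ and $Z_{v,\chi}(x)$ are non-zero and independent of $\chi$, as long as $\chi_v$ is trivial on $1+\varpi^m\mathcal O$.

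Let $P$ be the stabiliser of $e_n$, and let $K(m)$ be the principal congruence subgroup. By Bernstein's theorem, the inner product on a Whittaker model is given by integration over $N\backslash P$. By the theory of the Kirillov model, we can choose $W$ whose restriction to $P$ is non-zero and supported on $N\cdot(P\cap K(m))$. We can also choose $W'$ with $W'|_P=\overline{W}|_P$. Take $m'\ge m$ such that $K(m')$ fixes $W$ and $W'$. Let $\phi$ be the characteristic function of $e_n+\varpi^{m'}\mathcal O^n$, and put $x=W\otimes W'\otimes\phi$.

The function $\phi(e_ng)$ is supported on $PK(m')$. So $Z_{v,\chi}(x)$ is a fixed positive multiple of $\int_{N\backslash P}|W|^2$. Next, $(g\phi\,|\,\phi)$ vanishes unless $g\in K(m')bK(m')$ for some $b\in P$. In that case
\[ (gW\,|\,W)\,(gW'\,|\,W')=|(bW\,|\,W)|^2 ,\]
which vanishes unless $\det b\in1+\varpi^m\mathcal O$. The integrand of $\cI_{v,\chi}(x,x)$ is therefore independent of $\chi$, non-negative, and positive at the identity.
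\end{proof}

\subsection{Complex conjugation}

Theorem~\ref{thm:blx} computes the absolute value of a period. To compute its square we use a real structure.

Conjugating coordinates on $V$ changes the sign of $\langle\,,\rangle$, and induces an automorphism $h\mapsto\bar h$ of $H$. In the Schr\"odinger model attached to its two eigenspaces, complex conjugation is an antilinear operator $J$ on $\omega$. It satisfies $J\tau(u)=\tau(\bar u)J$ and $\vartheta(J\phi)=\overline{\vartheta(\phi)}$. By Schur's lemma, $Jh=\varepsilon(h)\bar hJ$ for a character $\varepsilon$ of $H(\A)$, which is trivial on $H(F)$ by (W3).

At a finite split place, conjugation exchanges $V_w$ and $V_{\bar w}$. So the local factor $J_v$ is a scalar times $\phi\mapsto g_v\cdot\overline{\hat\phi}$, where $\hat\phi$ is the Fourier transform and $g_v\in\GL_n(F_v)$. Formula (W1) now shows that $\bar h=g_v\,{}^th^{-1}g_v^{-1}$ and $\varepsilon_v=1$. An automorphic character of $H$ factors through the determinant, and is trivial if it is trivial at every split place. Hence $\varepsilon=1$.

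For $f\in\pi$, put $(Jf)(g)=\overline{f(\bar g)}$. By \cite[Ch.~4, II.1]{MVW} we have $J\pi\cong\pi$, and so $J\pi=\pi$ by multiplicity one \cite{KMSW}. We obtain an antilinear operator $J=\bigotimes J_v$ on $\pi\otimes\omega$, which preserves the line spanned by $\xi$. We scale $\xi$ so that it is fixed. Since $\det\bar h=(\det h)^{-1}$, the substitution $h\mapsto\bar h$ in \eqref{eq:Zdef} gives
\begin{equation}\label{eq:real}
\overline{Z_\chi(Jx)}=Z_\chi(x).
\end{equation}

\begin{lemma}\label{lem:J}
Let $v$ be a finite place.
\begin{itemize}
\item[(i)] If $v$ is not split in $E$, there is $x_v$ such that $\cI_{v,\chi}(x_v,J_vx_v)$ is a constant.
\item[(ii)] If $v$ is split in $E$, there is a constant $C_v'$ such that, for all $x_v$,
\[ \cI_{v,\chi}(x_v,J_vx_v)=C'_v\,\chi_v(\det g_v)\,\gamma(\half,\Pi_{1,w}\times\Pi_{2,w}\otimes\mu_w\chi_v)\,Z_{v,\chi}(x_v)^2 .\]
\end{itemize}
\end{lemma}

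\begin{proof}
(i) Here $\chi_v=1$. By our hypothesis and \cite{Sun}, we have $\cI_{v,\chi}(x,y)=c\,\ell(x)\overline{\ell(y)}$, where $c\ne0$ and $\ell$ spans the space of invariant functionals. The functional $x\mapsto\overline{\ell(J_vx)}$ is also invariant and non-zero, so it is a non-zero multiple of $\ell$. Any $x_v$ with $\ell(x_v)\ne0$ will do.

(ii) Let $\widetilde W(g)=W(w_n\,{}^tg^{-1})$, where $w_n$ is the long Weyl element. By Schur's lemma, $J_v$ is a scalar times $g_vJ^\circ$, where
\[ J^\circ(W\otimes W'\otimes\phi)=\overline{\widetilde W}\otimes\overline{\widetilde{W'}}\otimes\overline{\hat\phi}.\]
The local functional equation \cite{JPSS} says that $\overline{Z_{v,\chi}(J^\circ x_v)}$ is $Z_{v,\chi}(x_v)$ times the stated $\gamma$-factor, up to a sign. The sign is constant because $\chi_v(-1)=1$. Now apply Lemma~\ref{lem:split}.
\end{proof}

\subsection{Interpolation of central values}

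\begin{proof}[Proof of Theorem \ref{thmB}]
Choose a finite set $\Sigma$ containing the primes above $p$ and all primes at which the data are ramified. Outside $\Sigma$ we use the spherical vectors. At the non-split places of $\Sigma$, choose $x_v$ as in Lemma~\ref{lem:J}(i).

At the split places $v\in\Sigma$ not dividing $p$, choose $x_v$ such that
\[ Z_{v,\chi}(x_v)=L(\half,\Pi_{1,w}\times\Pi_{2,w}\otimes\mu_w\chi_v)\]
for all unramified $\chi_v$. This is possible because the $L$-factor is a finite sum of zeta integrals \cite{JPSS}; for $v\in\cT$ we take $x_{v,0}$. These choices define $x^\cT$. Let $\mathcal L_0$ be the measure of Proposition~\ref{prop:measure}.

By \eqref{eq:real}, for large $r$ we have
\[ \mathcal L_0(\chi)^2=p^{2k}\,Z_\chi(x_{\m_r})\,\overline{Z_\chi(Jx_{\m_r})}.\]
We expand the right side using Theorem~\ref{thm:blx} and Lemma~\ref{lem:J}, and consider the places of $\Sigma$ in turn. Write $\gamma_v$ for the $\gamma$-factor in Lemma~\ref{lem:J}(ii).

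A non-split place contributes a constant, and its Euler factor is also a constant. At a split place $v\nmid p$, the product $\gamma_vZ_{v,\chi}(x_v)^2$ is an $\varepsilon$-factor times the two Euler factors at $w$ and $\bar w$. Since $\chi_v$ is unramified, the $\varepsilon$-factor is a constant times a fixed power of $\chi_v(\varpi)$.

At $v\mid p$ we have $\gamma_v=\prod_{i,j}\gamma(\half,\eta_{v,ij})$. Also $\gamma(\half,\eta)\gamma(\half,\eta^{-1})=\eta(-1)=1$ for each $\eta=\eta_{v,ij}$. So Proposition~\ref{prop:zeta} gives
\[ \gamma_v\,Z_{v,\chi}(x_{v,r})^2=\prod_{i+j\le n}\gamma(\half,\eta_{v,ij})^{-1}\prod_{i+j>n}\gamma(\half,\eta_{v,ij}^{-1})^{-1}.\]

Collecting the constants into $\Omega$, we find that $\mathcal L_0(\chi)^2$ is $\chi(a)$ times the right side of the formula in Theorem~\ref{thmB}, for a fixed $a\in\Gamma$. As $p$ is odd, $a$ has a square root in $\Gamma$. The measure $\mathcal L=[a^{-1/2}]\,\mathcal L_0$ has the required property.
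\end{proof}

\end{document}
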